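\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{externalinput}[theorem]{External input}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\HH}{\mathcal H}
\newcommand{\JJ}{\mathcal J}
\newcommand{\ca}{\mathsf c}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cl}{\operatorname{cl}}

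\title{Polynomial-Time Decoding of Product-Expanding Codes\\ in Every Dimension over a Fixed Field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The sum code of $C_1,\dots,C_D$ is spanned by the arrays that carry a codeword of some $C_j$ on a single line in direction $j$. Its product expansion governs the distance of quantum product codes, and decoding those codes reduces to finding an approximately nearest word of the sum code. The existing polynomial-time algorithm for this task, due to Golowich and Guruswami, treats two Reed--Solomon codes whose rates sum to less than one.

We give a deterministic polynomial-time decoder for every number $D$ of directions. It applies to Reed--Solomon and algebraic-geometry codes whenever grid sets with few points on each line can be interpolated in low degree, and it approximates the nearest codeword within a constant factor on every input. We verify the interpolation property for curves over fields of characteristic two with pairwise coprime degrees. This gives, for every $D$ and all rates, explicit binary codes such that both the tuple and its dual are product-expanding and efficiently decodable. It also gives efficiently decodable, asymptotically good subsystem product codes over a fixed alphabet, with checks of weight $N^\epsilon$ and a transversal $\mathrm{CCZ}$ gate on all logical qudits. The main tool is a partition of unity of bounded degree, which splits any error into pieces supported on coordinate subspaces through a single point.
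\end{abstract}

\section{Introduction}

Let $C_j\subseteq F^{E_j}$, $j\in[D]$, be linear codes of lengths $n_j=|E_j|$, and put $\Omega=E_1\times\dots\times E_D$. A \emph{line} in direction $j$ is obtained by fixing all coordinates except the $j$th. A \emph{coded line} is an array that equals a word of $C_j$ on one such line and vanishes elsewhere. The coded lines span the \emph{sum code}
\[
S(C_1,\dots,C_D)=(C_1^\perp\otimes\dots\otimes C_D^\perp)^\perp .
\]
The tuple is \emph{$\rho$-product-expanding} if each $x$ in the sum code is a sum of coded lines whose lengths add up to at most $\wt(x)/\rho$~\cite{PK22,KP22}. This property underlies good quantum LDPC codes~\cite{PK22}, quantum locally testable codes~\cite{DLV24,GJ26,CHLT26}, and the product codes with transversal gates of Golowich and Guruswami~\cite{GG25}.

When the component codes have constant length, one decodes them by exhaustive search. When their length grows, as in homological and subsystem products~\cite{BH14,GG25}, product expansion shows that an error can be corrected but does not say how. Following~\cite[Definition~5.1]{GG25}, a \emph{$K$-decoder} is an algorithm that maps every $y\in F^\Omega$ to a word of the sum code $S$ at distance at most $K\operatorname{dist}(y,S)$ from $y$. We require decoders to be deterministic and to use polynomially many field operations in $|\Omega|$.

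\subsection{What is known, and the challenge}

Pairs of Reed--Solomon codes with rates summing to less than one are product-expanding by the theorem of Polishchuk and Spielman~\cite{PS94}. For $D\ge3$, random tuples are product-expanding over fields that grow with the length~\cite{KP25,CRS26}. Gay and Jeronimo~\cite{GJ26} and Chen, Huang, Liu and Tang~\cite{CHLT26} proved expansion at all rates for Reed--Solomon codes on certain norm-one sets, again over growing fields; related conjectures appear in~\cite{BV26,BLN26}. Over a fixed field, Ding and Hsieh~\cite{DH26} proved that three copies of a low-degree algebraic-geometry code are product-expanding. Their result is one-sided and specific to three directions, and it comes with no decoder.

On the algorithmic side, Golowich and Guruswami gave an $O(1)$-decoder for two Reed--Solomon codes whose rates sum to at most $1-\epsilon$~\cite[Theorem~5.2]{GG25}. We know of no earlier decoder for three or more algebraic codes, or for two of high rate.

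The difficulty already appears in their work. The classical method looks for a low-degree locator $f$ such that $fy$ lies in a slightly larger code, and erases the zeros of $f$~\cite{Pel92}. But the error may agree along a line with a rational function of small degree. Its denominator is then a locator, although the error fills the line. In higher dimension such errors occur on coordinate subspaces of every dimension. Moreover, where subspaces cross, multiplication by polynomials need not separate their contributions.

\subsection{The central question and the main results}

\begin{question}[Efficient product expansion]\label{q:main}
Are there, for every $D$, explicit codes of growing length and constant rate over a fixed field such that the tuple and its dual are both product-expanding and both have $O(1)$-decoders?
\end{question}

\begin{mainthm}[Decodable binary codes]\label{thm:A}
Fix $D\ge2$ and $r_1,\dots,r_D\in(0,1)$. There are constants $\rho,K>0$ and, for infinitely many $n$, explicit binary codes $C_1,\dots,C_D$ of length $n$ and rates $r_j+o(1)$ with the following property. Each of the tuples $(C_j)_j$ and $(C_j^\perp)_j$ consists of codes of distance $\Omega(n)$, is $\rho$-product-expanding, and has a $K$-decoder. The decomposition into coded lines is also computable in polynomial time.
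\end{mainthm}

Theorem~\ref{thm:A} is an instance of a criterion that holds in any characteristic. A \emph{system} over a finite field $F$ consists of curves $X_1,\dots,X_D$, sets $E_j\subseteq X_j(F)$ of size $n_j$, and points $P_j\in X_j(F)\setminus E_j$. Let $g_j=\max\{1,g(X_j)\}$. For a vector $u$ of degrees put
\[
V(u)=L(u_1P_1)\otimes\dots\otimes L(u_DP_D).
\]
A set $T\subseteq\Omega$ is \emph{$\delta$-light} if it has at most $\delta n_j$ points on every line in direction $j$, for all $j$. A \emph{subsystem} keeps only some of the directions.

\begin{definition}[Interpolating system]\label{def:interp}
Let $0<\delta<1$, $\delta n_j\ge2$ and $u_j\ge2g_j+1$. A system is \emph{$(\delta,u)$-interpolating} if, in it and in each of its subsystems, evaluation $V(u)\to F^T$ is onto for every $\delta$-light set $T$.
\end{definition}

\begin{mainthm}[Decoding criterion]\label{thm:B}
Put $c_D=(2^D+D+1)(D+2)2^{D+1}$ and $K=(1+2^D/\delta)^D$. In a $(\delta,u)$-interpolating system, let $C_j$ be the dual of the evaluation code $C_L(E_j,G_j)$, where $c_Du_j\le\deg G_j<n_j$. Then:
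\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item $(C_1,\dots,C_D)$ is $1/(DK)$-product-expanding, and the decomposition is computable in polynomial time;
\item it has a $K$-decoder;
\item this decoder recovers exactly every error whose support is $\delta/2$-light.
\end{enumerate}
\end{mainthm}

The algorithm is given bases of the evaluation codes with divisors $tP_j$ and $G_j-tP_j$. The hypothesis follows from product expansion at high rate (Lemma~\ref{lem:converse}). Thus, for curves whose genus is a small fraction of the length, \emph{product expansion at all rates implies efficient decoding}. In particular the Reed--Solomon codes of~\cite{CHLT26} are decodable in every dimension (Corollary~\ref{cor:RS}).

\begin{maincor}[Quantum product codes]\label{cor:C}
For every $\epsilon>0$ and $r\ge2$ there are a finite field $F$ and an explicit family of $[[N,\Theta(N),\Theta(N)]]$ subsystem CSS codes over $F$ with gauge generators of weight $O(N^\epsilon)$, a transversal $C^{r-1}Z$ gate on all logical qudits, and a polynomial-time decoder for $\Theta(N)$ adversarial errors.
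\end{maincor}

For $\mathrm{CCZ}$, the codes of~\cite{GG25} have weight $O(N^{1/2})$, a growing alphabet and a decoder, or else weight $O(N^{1/3})$, an exponential alphabet and distance $N^{1-\epsilon}$.

\paragraph{Scope.}
Our main contribution is the algorithm; the expansion statements are proved along the way because its analysis needs them. The codes in our tuples are different from one another. If two directions have the same curve and evaluation set, the diagonal is a light set that cannot be interpolated in low degree. So Theorem~\ref{thm:B} does not decode the triple of~\cite{DH26}, and we do not decide whether four copies of their code expand. Nor does it contain the two-code theorem of~\cite{GG25}, which allows equal evaluation sets. Transversal non-Clifford gates on good codes with checks of constant weight are known from cubical complexes~\cite{LLHL26}; Corollary~\ref{cor:C} concerns plain tensor products and does not compete on check weight. Our constants are large, and the running time is not close to linear.

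\subsection{Technical overview}

\emph{Closed sets.} Following Kalachev and Panteleev~\cite{KP25}, we enlarge the support of an error by adding every line on which it has many points. The resulting closed set is larger by only a constant factor, and it is a union of coordinate subspaces, which we call flats.

\emph{A partition of unity.} A \emph{star} is a union of flats through one point. Given a closed set, we write the constant $1$ as a sum of low-degree functions, each supported on a star when restricted to that set. Multiplication by these functions cuts a word into pieces supported on stars, where expansion is elementary linear algebra. This takes the place of the analysis of crossing divisors in~\cite{DH26}, and it works in any dimension.

\emph{Searching for stars.} A closed set can be complicated, but there are only $O(|\Omega|)$ stars. The decoder tests each star for a low-degree multiple of the syndrome that is supported there. Simpler stars are tested with more multipliers and are preferred. If a star containing a wrong flat passes, the partition of unity produces a simpler star that also passes. So the decoder never erases a wrong flat, and it ends with the smallest closed set that explains the syndrome.

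\emph{Coprime fields.} If the curves are defined over fields of coprime degrees, then squaring in one coordinate fixes every grid point. We use this to make the gradient of a function point along a chosen axis. That use of Frobenius is taken from the Reed--Solomon proof of~\cite{CHLT26}; see also~\cite{GJ26}, and~\cite{BV26} for coprimality. The Cartier operator then halves degrees while preserving zeros, as in the theory of Frobenius splitting~\cite{BK05}.

\subsection{Status of the argument and external inputs}

Besides standard facts about curves~\cite{Sti09}, the K\"unneth formula, the Koszul complex and the Cartier operator, we use two results: the towers of~\cite{BBGS15} (External Input~\ref{ext:tower}), and the expansion theorem of~\cite{CHLT26}, which is needed only for Corollary~\ref{cor:RS}. \emph{Explicit} has the meaning of~\cite[Section~3.2]{DH26}: the towers are given by recursive equations, and Riemann--Roch spaces are computed by the algorithm of Hess~\cite{Hess02}.

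\paragraph{Conventions.}
Curves are smooth, projective and geometrically irreducible. Divisors defining codes are disjoint from the evaluation points. Products of functions and arrays are pointwise. We write $F^M$ for the arrays supported on $M$, and $I_M(u)$ for the functions in $V(u)$ that vanish on $M$.

\paragraph{Organisation.}
Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:family} constructs interpolating systems. Section~\ref{sec:generation} proves the partition of unity and exact generation, and Section~\ref{sec:decoder} gives the decoder. Section~\ref{sec:proof} proves the main theorems, and Section~\ref{sec:quantum} treats quantum codes.

\section{Evaluation codes and closed sets}\label{sec:prelim}

\subsection{Evaluation codes}

Let $X$ be a curve of genus at most $g$, with a rational point $P$ and a set $E$ of $n$ other rational points. We use the following consequences of the Riemann--Roch theorem~\cite[Chapters~1 and~2]{Sti09}. A divisor of degree at least $2g-1$ has no $H^1$. It has no base points from degree $2g$ on, and is very ample from degree $2g+1$ on. The space $L(uP)$ takes arbitrary values on any $u-2g+1$ points of $E$. If $2g(X)-2<\deg G<n$, then $C_L(E,G)$ has dimension $\deg G+1-g(X)$ and distance at least $n-\deg G$, and
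\begin{equation}\label{eq:dual}
C_L(E,G)^\perp=C_L(E,G')\quad\text{for some $G'$ of degree } n-\deg G+2g(X)-2 .
\end{equation}

\begin{lemma}[Pencils]\label{lem:pencil}
Let $v\ge2g$, and let $\varphi\in L(vP)$ have pole order exactly $v$. Suppose $v+2g\le\deg G<n-v$, and put $A=C_L(E,G)$ and $A^\pm=C_L(E,G\pm vP)$. Then
\[
A^+=A+\varphi A,\qquad (A^-)^\perp=A^\perp+\varphi A^\perp .
\]
\end{lemma}

\begin{proof}
A function $f\in L(G)$ satisfies $\varphi f\in L(G)$ exactly when $f\in L(G-vP)$. Hence $L(G)+\varphi L(G)$ has dimension $2\dim L(G)-\dim L(G-vP)=\dim L(G+vP)$, which gives the first identity. Evaluation is injective on $L(G+vP)$, so $A^-=\{a\in A:\varphi a\in A\}$. This is the orthogonal complement of $A^\perp+\varphi A^\perp$.
\end{proof}

\subsection{Flats, stars and closed sets}

For $z\in\Omega$ and $J\subseteq[D]$, the \emph{flat} $\Pi(z,J)$ of \emph{type} $J$ consists of the points that agree with $z$ outside $J$. For a nonempty family $\JJ$ of subsets of $[D]$ that is closed under taking subsets, the \emph{star} with centre $z$ and family $\JJ$ is
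\[
Z=\bigcup_{J\in\JJ}\Pi(z,J)=\bigl\{x\in\Omega:\{j:x_j\ne z_j\}\in\JJ\bigr\}.
\]
Its \emph{size} is $|\JJ|$. A point is a star of size $1$, and $\Omega$ is a star of size $2^D$. A line not contained in a star meets it in at most one point.

A set $M$ is \emph{$\varepsilon$-closed} if every line, in any direction $j$, either lies in $M$ or meets $M$ in at most $\varepsilon n_j$ points. Intersections of $\varepsilon$-closed sets are $\varepsilon$-closed. We write $\cl(T)$ for the smallest $\delta/2$-closed set containing $T$; it is found by repeatedly adding violating lines. The next bound is a version of one in~\cite{KP25}.

\begin{lemma}[Size of the closure]\label{lem:closure}
$|\cl(T)|\le K|T|$, where $K=(1+2^D/\delta)^D$.
\end{lemma}

\begin{proof}
Put $\tau=\delta/2^D$. Call a flat $\Pi$ of type $J$ dense if $|T\cap\Pi|\ge\tau^{|J|}|\Pi|$, and let $M\supseteq T$ be the union of the dense flats. Flats of one type are disjoint, so $|M|\le\sum_J\tau^{-|J|}|T|=K|T|$.

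Suppose a line $\ell\not\subseteq M$ in direction $j$ has more than $\delta n_j/2$ points in $M$. Each lies on a dense flat whose type omits $j$, so more than $\tau n_j$ of them lie on dense flats of one type $J$. These flats are distinct and lie in the flat of type $J\cup\{j\}$ through $\ell$. That flat is then dense, contradicting $\ell\not\subseteq M$. So $M$ is $\delta/2$-closed.
\end{proof}

\section{The code family and interpolation on light sets}\label{sec:family}

\subsection{The towers}

\begin{externalinput}[{\cite[Section~3]{BBGS15}}]\label{ext:tower}
For $d=2e+1\ge3$ there is a recursive tower $F_1\subset F_2\subset\cdots$ of function fields over $\F_{2^d}$, with $2\le[F_{i+1}:F_i]\le2^{d-1}$, such that $F_i$ has at least $N_i=(2^d-1)[F_i:F_1]$ rational places and genus at most $1+N_i/(2^e-1)$.
\end{externalinput}

\begin{lemma}[Curves over coprime fields]\label{lem:curves}
Given $D$ and $\beta>0$, there are fields $k_1,\dots,k_D$ of characteristic two and pairwise coprime degrees, and a constant $\Lambda$, with the following property. For all large $n$ there are powers of two $n_j\in[n,\Lambda n]$ and explicit curves $X_j$ over $k_j$ with at least $2n_j$ rational points and $g_j\le\beta n_j$.
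\end{lemma}

\begin{proof}
Take the degrees to be distinct large primes. In each tower choose the first floor with $N_i\ge4n$, and let $n_j$ be the power of two in $(N_i/4,N_i/2]$.
\end{proof}

For the rest of this section, $k_1,\dots,k_D$ are finite fields of characteristic two and pairwise coprime degrees, and $X_j$, $P_j$ and the points of $E_j$ are defined over $k_j$. By coprimality $F=k_1\otimes_{\F_2}\dots\otimes_{\F_2}k_D$ is a field, and we regard the data as a system over $F$.

\begin{theorem}[Interpolation on light sets]\label{thm:interp}
Let $\gamma>0$, and let $s_j$ be integers with $\max\{12g_j+1,\gamma n_j\}\le s_j\le n_j$. If $\delta<(\gamma/3)^D$ and $\delta n_j\ge2$ for all $j$, then the system is $(\delta,(4D+1)s)$-interpolating.
\end{theorem}

\subsection{Operators in one coordinate}

Let $R_j=\bigcup_uL(uP_j)$, formed over $k_j$. The Cartier operator $\mathcal C$ is an additive map on differentials. In a local parameter $t$ it is given by $\mathcal C(h\,dt)=\mathcal C_0(h)\,dt$, where
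\[
\mathcal C_0\Bigl(\sum_ic_it^i\Bigr)=\sum_ic_{2i+1}^{1/2}\,t^i .
\]
Fix $a\in E_j$. The bundles $\omega^{\pm1}(4g_jP_j)$ on $X_j$ are very ample. So there are a vector field $\theta$ and differentials $\eta_0,\eta_1$, with poles only at $P_j$ and of order at most $4g_j$ there, whose orders at $a$ are $0$, $0$ and $1$ respectively. Define the \emph{operators attached to $a$} on $R_j$ by
\[
\partial f=\theta(df),\qquad \ca_if=\theta\bigl(\mathcal C(f\eta_i)\bigr)\quad(i=0,1).
\]
If $f$ has pole order at most $w$, then $\partial f$ has pole order at most $w+4g_j+1\le w+s_j$. The function $\ca_if$ has pole order at most $(w+4g_j+1)/2+4g_j\le(w+s_j)/2$.

Now $V(u)$ is the tensor product over $\F_2$ of the $k_j$-spaces $L(u_jP_j)$. Hence \emph{every additive operator on $R_j$ acts on $\bigcup_uV(u)$ through the $j$th factor}. This applies to $\partial$, to $\ca_i$, and to squaring, which we denote by $\Phi_j$.

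At $z\in\Omega$, a function has an expansion in $F[[t_1,\dots,t_D]]$, where $t_j$ is a local parameter at $z_j$ defined over $k_j$. Let $\psi_j$ be the automorphism of $F$ that squares $k_j$ and fixes the other $k_l$. The following descriptions hold on pure tensors, and therefore in general.
\begin{itemize}[itemsep=1pt]
\item $\Phi_j$ applies $\psi_j$ to the coefficients and replaces $t_j$ by $t_j^2$.
\item $\partial$ differentiates in $t_j$ and multiplies by the series of $\theta$.
\item $\ca_i$ multiplies by the series of $\eta_i$, applies $\mathcal C_0$ in the variable $t_j$ with $\psi_j^{-1}$ in place of the square root, and multiplies by the series of $\theta$.
\end{itemize}
The \emph{$j$-order} of $f$ at $z$ is the order in $t_j$ of its expansion after the other variables are set to zero.

\begin{lemma}[A simple zero]\label{lem:simple}
For every nonempty $\delta$-light set $T$ and every direction $j$, some $f\in I_T(s)$ has $j$-order one at some point of $T$.
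\end{lemma}

\begin{proof}
Split each $E_l$ into at most $3/\gamma$ parts of size at most $s_l-2g_l+1$. The space $V(s)$ takes arbitrary values on each of the resulting boxes. So every $T'\subseteq\Omega$ imposes at least $(\gamma/3)^D|T'|$ independent conditions on $V(s)$. Let $T'$ be the union of the lines in direction $j$ that meet $T$. Since $|T'|\ge|T|/\delta$, it imposes more than $|T|$ conditions. Some function in $I_T(s)$ is therefore nonzero on one of these lines, and has finite $j$-order at a point of $T$.

Choose $f\in I_T(s)$ and $z\in T$ for which the $j$-order $\mu$ is least, and suppose $\mu\ge2$. Take $i\in\{0,1\}$ with $\mu+i$ odd, and apply the operator $\ca_i$ attached to $z_j$. Then $\ca_if\in V(s)$. At every point of $T$ the function $f$ has $j$-order at least two, so $\ca_if$ vanishes there. At $z$ it has $j$-order $\lfloor\mu/2\rfloor$, which contradicts minimality.
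\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
Subsystems satisfy the same hypotheses, and surjectivity is preserved by field extension, so it suffices to treat the whole system. Suppose that $x_0\ne0$ has $\delta$-light support and is orthogonal to $V((4D+1)s)$.

\emph{Step 1: simple zeros in all directions.} For $j=1,\dots,D$ in turn, apply Lemma~\ref{lem:simple} to $\supp x_{j-1}$ and the direction $j$, obtaining $f_j$ and a point $z$. With $\partial$ attached to $z_j$, put $x_j=(\partial f_j)\,x_{j-1}$. This array is nonzero at $z$. Since $\partial f_j\in V(2s)$, the array $x_D$ is nonzero and orthogonal to $V((2D+1)s)$. Every $f_j$ has $j$-order one at every point of $T=\supp x_D$.

\emph{Step 2: straightening the gradients.} Put $\tilde f_j=\bigl(\prod_{l\ne j}\Phi_l\bigr)f_j\in V(2s)$. At each $z\in T$, its expansion is a nonzero multiple of $t_j$ plus terms of degree at least two. Hence $\sigma=\prod_j\tilde f_j\in V(2Ds)$ has expansion $b_z\,t_1\cdots t_D$ plus terms of degree greater than $D$, with $b_z\ne0$.

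\emph{Step 3: contraction.} Fix $z^*\in T$, and let $\ca$ be the product over $j$ of the operators $\ca_0$ attached to $z^*_j$. For any function $f$ and any $z\in T$,
\[
\ca(\sigma f)(z)=\theta(z)\bigl(\eta(z)\,b_z\,f(z)\bigr)^{1/2},
\]
where $\theta(z)$ and $\eta(z)$ are the products of the constant terms of the series of the chosen vector fields and differentials. Both are nonzero at $z^*$. So $f\mapsto\ca(\sigma f)$ preserves the property of vanishing on $T\setminus\{z^*\}$ but not at $z^*$. It maps $V(w)$ into $V\bigl(\lfloor(w+(2D+1)s)/2\rfloor\bigr)$. Start from a function of large degree with this property and iterate. We reach one in $V((2D+1)s)$, and it is not orthogonal to $x_D$. This is a contradiction.
\end{proof}

\section{A partition of unity and exact generation}\label{sec:generation}

In this section and the next, the system is any $(\delta,u)$-interpolating system, and
\[
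v=(D+2)2^{D+1}u .
\]
All statements and proofs apply to subsystems with the same $v$. For $M\subseteq\Omega$ and $z\in\Omega$, let $M^z$ be the union of the flats through $z$ that lie in $M$. It is a star if $z\in M$, and empty otherwise.

\subsection{The partition of unity}

\begin{proposition}[Partition of unity]\label{prop:partition}
If $M$ is $\delta$-closed, then
\[
V(v)=\sum_{z\in\Omega}I_{M\setminus M^z}(v).
\]
\end{proposition}

\begin{proof}
We may extend scalars to an algebraic closure, and assume $M\ne\Omega$. Let $Y=\prod_jX_j$, and let $\HH$ be the box product of the bundles $\mathcal O(u_jP_j)$. It is very ample, and $V(iu)=H^0(Y,\HH^i)$.

\emph{Step 1: light sets have no other base points.} Let $T$ be $\delta$-light and $y\in Y\setminus T$. Choose a section $h$ of $\HH$ that vanishes at $y$ and at no point of $T$, and a section $f$ of $\HH^2$ that is nonzero at $y$. By interpolation, some section $f'$ of $\HH$ equals $f/h$ on $T$. Then $f-hf'\in I_T(2u)$ is nonzero at $y$. The same holds in every subsystem.

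\emph{Step 2: the sum has no base points.} Let $y\in Y$, and choose $z\in\Omega$ with $z_j=y_j$ whenever $y_j\in E_j$. For $J\subsetneq[D]$, consider the maximal flats of $M$ that have type $J$ and do not contain $z$. They form a subset $T_J$ of $\prod_{j\notin J}E_j$. This set is $\delta$-light: a line in direction $k$ with more than $\delta n_k$ of its points would, by closedness, put a larger flat inside $M$. The projection of $y$ is not in $T_J$, since otherwise the corresponding flat would contain $z$.

By Step~1, some section in the variables outside $J$ vanishes on $T_J$ and not at $y$. Multiply it by a section in the variables of $J$ that is nonzero at $y$, to obtain a section of $\HH^2$. Take the product of these sections over all $J\subsetneq[D]$, with one more section of $\HH^2$ that is nonzero at $y$. Every point of $M\setminus M^z$ lies on a maximal flat avoiding $z$. So the product belongs to $I_{M\setminus M^z}(w)$, where $w=2^{D+1}u$, and it is nonzero at $y$. Thus $W=\sum_zI_{M\setminus M^z}(w)$ has no base points.

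\emph{Step 3: the Koszul complex.} Since $\dim Y=D$, there are $D+1$ sections in $W$ without a common zero. Their Koszul complex is exact. Twist it so that its last term has degrees $v=(D+2)w$. All its terms are then sums of box products with degrees at least $w_j>2g_j-2$, which have no higher cohomology by the K\"unneth formula. So the complex is exact on global sections, and $V(v)=W\cdot V(v-w)$.
\end{proof}

\subsection{Exact generation}

\begin{lemma}[Generation on a star]\label{lem:star}
Let $Z$ be a star with centre $z$, and let $C_j$ be any codes such that $C_j$ does not contain the unit vector $e_{z_j}$. Every word of $S(C_1,\dots,C_D)$ supported on $Z$ is a sum of coded lines in $Z$.
\end{lemma}

\begin{proof}
Choose a basis of $F^{E_j}$ that contains $e_{z_j}$ and a basis of $C_j$. Consider the product basis $b=b_1\otimes\dots\otimes b_D$, and put $J(b)=\{j:b_j\ne e_{z_j}\}$. The space $F^Z$ is spanned by the $b$ with $J(b)\in\JJ$. The sum code is spanned by the $b$ with $b_j\in C_j$ for some $j$. Their intersection is therefore spanned by the $b$ with both properties. Such a $b$ has $j\in J(b)$, and is a sum of coded lines in direction $j$ inside $\Pi(z,J(b))$.
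\end{proof}

\begin{theorem}[Exact generation on closed sets]\label{thm:generation}
Let $A_j=C_L(E_j,G_j)$ with $\deg G_j\ge(D+1)v_j$, and let $C_j=A_j^\perp$. If $M$ is $\delta$-closed, every $x\in S(C_1,\dots,C_D)$ supported on $M$ is a sum of coded lines in $M$.
\end{theorem}

\begin{proof}
We keep $v$ fixed and use induction on the number of directions. With no directions the sum code is zero. Put $A_j^-=C_L(E_j,G_j-v_jP_j)$ and $C_j'=(A_j^-)^\perp\supseteq C_j$. The divisor of $A_j^-$ has no base points, so $C'_j$ contains no unit vector.

\emph{Step 1: generation by the larger codes.} By Proposition~\ref{prop:partition}, write $1=\sum_zf_z$ with $f_z\in I_{M\setminus M^z}(v)$. The array $f_zx$ is supported on $M^z$ and orthogonal to $\bigotimes_jA_j^-$. By Lemma~\ref{lem:star}, $x=\sum_zf_zx$ is a sum of lines in $M$ coded by the $C_j'$.

\emph{Step 2: return to the original codes.} We repair one direction at a time, as in the treatment of subcodes in~\cite{KP25}. Suppose $x=\sum_kx_k$, where $x_k$ is a sum of lines in $M$ in direction $k$, coded by $C_k^*$. Here $C_k^*=C_k$ for $k<j$ and $C_k^*=C_k'$ for $k\ge j$.

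Let $M_j\subseteq\prod_{k\ne j}E_k$ index the lines in direction $j$ that lie in $M$. This set is $\delta$-closed, because $M$ is. Choose $c_1,c_2,\dots\in C_j'$ forming a basis modulo $C_j$, and $a_1,a_2,\dots\in A_j$ dual to them. Let $y_i$ be the contraction of $x_j$ with $a_i$ in direction $j$. Then $x_j-\sum_ic_i\otimes y_i$ is a sum of lines in $M$ coded by $C_j$.

The array $y_i$ is supported on $M_j$. It is orthogonal to every $w\in\bigotimes_{k\ne j}(C_k^*)^\perp$, since $a_i\otimes w$ is orthogonal to $x$ and to each $x_k$ with $k\ne j$. By induction, $y_i$ is a sum of lines in $M_j$ coded by the $C_k^*$. Hence $c_i\otimes y_i$ is a sum of lines in $M$ in the directions $k\ne j$, coded by the $C_k^*$, and can be absorbed into those $x_k$. This repairs direction $j$.
\end{proof}

\section{The decoder}\label{sec:decoder}

\subsection{Setting and algorithm}

Let the divisors $G_j$ be as in Theorem~\ref{thm:B}, and put $m=2^D$, so that $(m+D+1)v_j\le\deg G_j<n_j$. For $0\le t\le m$ and $M\subseteq\Omega$ define
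\[
A^{(t)}=\bigotimes_jC_L\bigl(E_j,\,G_j-(m-t)v_jP_j\bigr),\qquad N_t(M)=(A^{(t)})^\perp+F^M .
\]
Theorem~\ref{thm:generation} applies at each of these levels, and also when different directions are at different levels. The sum code is $S=(A^{(m)})^\perp$. For the received word $y$ put
\[
\Sigma_t=\{fy:f\in V((m-t)v)\}.
\]
These definitions give
\begin{equation}\label{eq:levels}
V(v)\,\Sigma_t\subseteq\Sigma_{t-1},\qquad V(v)\,N_t(M)\subseteq N_{t-1}(M),\qquad y\in N_m(M)\ \Rightarrow\ \Sigma_t\subseteq N_t(M).
\end{equation}
Let $R\subseteq\Omega$. A pair $(t,Z)$, consisting of a level $1\le t\le m$ and a star $Z$ of size at most $t$, is \emph{active for $R$} if
\[
\Sigma_t\cap N_t(R\cup Z)\not\subseteq N_t(R).
\]

\paragraph{The algorithm.}
Start with $R=\varnothing$. While there is an active pair, choose one with the least $t$ and replace $R$ by $\cl(R\cup Z)$. When there is none, find $e\in F^R$ with $y-e\in S$ and output $y-e$.

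\medskip
There are at most $2^m|\Omega|$ stars, and activity is tested by Gaussian elimination. An active star is not contained in $R$, so there are at most $|\Omega|$ rounds. At the end $(m,\Omega)$ is inactive, so $y\in N_m(R)$ and $e$ exists. It remains to show that $R$ stays small.

\subsection{Changing the level}

\begin{lemma}[Saturation]\label{lem:saturation}
Let $R$ be $\delta$-closed and $2\le t\le m$. If $V(v)\,x\subseteq N_{t-1}(R)$, then $x\in N_t(R)$.
\end{lemma}

\begin{proof}
Choose $\varphi_j\in L(v_jP_j)$ of pole order exactly $v_j$. Let $A=\bigotimes_kA_k$, where each factor is at level $t-1$ or $t$, and $A_j$ is at level $t-1$. Let $A^\pm$ be obtained by raising or lowering the level of the $j$th factor by one. We claim that for any array $x$,
\begin{equation}\label{eq:raise}
x,\ \varphi_jx\in A^\perp+F^R\quad\Longrightarrow\quad x\in(A^+)^\perp+F^R .
\end{equation}

Write $x=c+r$ and $\varphi_jc=c'+r'$ with $c,c'\in A^\perp$ and $r,r'\in F^R$. Then $r'$ is orthogonal to $A^-$. By Theorem~\ref{thm:generation} it is a sum of lines in $R$, coded by $(A_j^-)^\perp$ in direction $j$ and by $A_k^\perp$ in the other directions. By Lemma~\ref{lem:pencil}, $(A_j^-)^\perp=A_j^\perp+\varphi_jA_j^\perp$. Hence $r'=\varphi_jb+b'$ with $b,b'\in A^\perp\cap F^R$. Both $c-b$ and $\varphi_j(c-b)=c'+b'$ are orthogonal to $A$. So $c-b$ is orthogonal to $A+\varphi_jA=A^+$, and $x=(c-b)+(b+r)$ proves~\eqref{eq:raise}.

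Now let $x$ be as in the lemma. For every $J\subseteq[D]$ the array $x\prod_{k\in J}\varphi_k$ lies in $N_{t-1}(R)$. Apply~\eqref{eq:raise} for $j=1,\dots,D$ in turn. After step $j$, the first $j$ factors are at level $t$, and the membership holds for all $J\subseteq\{j+1,\dots,D\}$.
\end{proof}

\subsection{The decoder never leaves the closure}

\begin{proposition}[Least active stars are correct]\label{prop:sound}
Let $R\subseteq Q$ be $\delta/2$-closed sets with $y\in N_m(Q)$. If $(t,Z)$ is active for $R$ and $t$ is least, then $Z\subseteq Q$.
\end{proposition}

\begin{proof}
Suppose $Z\not\subseteq Q$, and put $M=Q\cap Z$. Choose $x\in\Sigma_t\cap N_t(R\cup Z)$ with $x\notin N_t(R)$.

\emph{Step 1: $x\in N_t(R\cup M)$.} By~\eqref{eq:levels}, $x\in N_t(Q)$. So modulo $(A^{(t)})^\perp$ the array $x$ equals some $x_1\in F^Q$ and some $x_2\in F^{R\cup Z}$. A line in direction $j$ that lies in neither $Q$ nor $Z$ meets $Q\cup Z$ in at most $\delta n_j/2+1\le\delta n_j<n_j$ points. Thus $Q\cup Z$ is $\delta$-closed, and each of its lines lies in $Q$ or in $Z$. By Theorem~\ref{thm:generation}, $x_1-x_2=a+b$, where $a$ and $b$ are sums of coded lines of level $t$ in $Q$ and in $Z$ respectively. The array $x_1-a=x_2+b$ represents $x$ and is supported on $Q\cap(R\cup Z)=R\cup M$.

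In particular $M\ne\varnothing$. So $Z$ is not a single point, and $t\ge2$.

\emph{Step 2: localisation to a star of $M$.} By Lemma~\ref{lem:saturation} there is $f\in V(v)$ with $fx\notin N_{t-1}(R)$. The set $M$ is $\delta$-closed, as the intersection of two such sets. By Proposition~\ref{prop:partition} we may therefore take $f\in I_{M\setminus M^z}(v)$ for some $z$. Then
\[
fx\in\Sigma_{t-1}\cap N_{t-1}(R\cup M^z),\qquad fx\notin N_{t-1}(R).
\]
So $M^z$ is nonempty. It is the star with centre $z$ and family $\JJ'=\{J:\Pi(z,J)\subseteq M\}$.

\emph{Step 3: the new star is smaller.} Let $Z$ have centre $z^0$ and family $\JJ$. For $J\in\JJ'$, choose a point of $\Pi(z,J)$ that differs from $z^0$ in every coordinate of $J$. It lies in $Z$, so the set $J^*\supseteq J$ of coordinates in which it differs from $z^0$ belongs to $\JJ$. This shows $\JJ'\subseteq\JJ$.

Since $Z\not\subseteq Q$, some maximal member $J$ of $\JJ$ has $\Pi(z^0,J)\not\subseteq Q$. If this $J$ belonged to $\JJ'$, maximality would force $J^*=J$, and then $\Pi(z^0,J)=\Pi(z,J)\subseteq Q$. Hence $\JJ'\subsetneq\JJ$, and $M^z$ has size at most $t-1$. So $(t-1,M^z)$ is active for $R$, which contradicts the choice of $t$.
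\end{proof}

\begin{corollary}[Minimal closed support]\label{cor:minimal}
The final set $R$ of the algorithm is contained in every $\delta/2$-closed set $Q$ with $y\in S+F^Q$.
\end{corollary}

\begin{proof}
If $R\subseteq Q$ before a round, then $Z\subseteq Q$ by Proposition~\ref{prop:sound}, and so $\cl(R\cup Z)\subseteq Q$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{The decoding criterion}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
(a) Let $x\in S$ and $M=\cl(\supp x)$. By Theorem~\ref{thm:generation}, $x$ is a sum of coded lines in $M$, and these are found by solving a linear system. Lines in one direction are disjoint, so their total length is at most $D|M|\le DK\wt(x)$ by Lemma~\ref{lem:closure}.

(b) Write $y=c+e_0$, where $c\in S$ is nearest to $y$. Corollary~\ref{cor:minimal} gives $R\subseteq\cl(\supp e_0)$. Hence $\wt(e)\le|R|\le K\wt(e_0)$.

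(c) Let $y=c+e_0$, where $c\in S$ and $T=\supp e_0$ is $\delta/2$-light. Then $T$ is $\delta/2$-closed, so $R\subseteq T$. The word $e-e_0\in S$ is supported on $T$, which contains no line. By Theorem~\ref{thm:generation} it is zero.
\end{proof}

\begin{lemma}[Expansion implies interpolation]\label{lem:converse}
Suppose that every nonempty subtuple of the codes $C_L(E_j,u_jP_j)^\perp$ is $\rho$-product-expanding. For $\delta<\rho$, evaluation $V(u)\to F^T$ is onto for every $\delta$-light set $T$ in every subsystem.
\end{lemma}

\begin{proof}
Otherwise some nonzero word $x$ of the corresponding sum code has $\delta$-light support. It is a sum of coded lines of total length at most $\wt(x)/\rho$. These lines cover its support, so $\wt(x)\le\delta\wt(x)/\rho$, a contradiction.
\end{proof}

\begin{corollary}[Reed--Solomon codes]\label{cor:RS}
Fix $D\ge2$ and $\beta>0$. Let $q_j=4^{a+j}$ and $E_j=\{z\in\F_{q_j^2}:z^{q_j+1}=1\}$, and let $F$ be a finite field containing these sets. For large $a$, all Reed--Solomon codes on $E_1,\dots,E_D$ with redundancies at least $\beta n_j$ have a $K$-decoder, with $K$ depending only on $D$ and $\beta$.
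\end{corollary}

\begin{proof}
By~\cite[Theorem~5.4]{CHLT26}, for each $\beta'>0$, every subtuple of Reed--Solomon codes on these sets with redundancies at least $\beta'n_j$ is $\rho(D,\beta')$-product-expanding. Take $\beta'=\beta/(2c_D)$ and $u_j=\lfloor\beta'n_j\rfloor$. Up to rescaling coordinates, $C_L(E_j,u_j\infty)^\perp$ is a Reed--Solomon code of redundancy $u_j+1$. Apply Lemma~\ref{lem:converse} and Theorem~\ref{thm:B}.
\end{proof}

\subsection{Codes over a fixed field}

\begin{lemma}[Choice of parameters]\label{lem:parameters}
For every $D$ and $\gamma_0\in(0,1)$ there are a field $F$ of characteristic two, a constant $\delta>0$, and an infinite family of systems as in Lemma~\ref{lem:curves}, with $g_j\le\gamma_0n_j/10$, such that Theorem~\ref{thm:B} applies with this $\delta$ whenever $\gamma_0n_j\le\deg G_j<n_j$. The same holds for their subsystems, and after conjugating each direction by its own automorphism of $F$.
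\end{lemma}

\begin{proof}
Put $\gamma=\gamma_0/(2c_D(4D+1))$, $\beta=\gamma/13$, $s_j=\lceil\gamma n_j\rceil$ and $\delta=(\gamma/3)^D/2$. On the curves of Lemma~\ref{lem:curves} choose $E_j$ and $P_j$ among the $k_j$-rational points. For large $n$, Theorem~\ref{thm:interp} applies, and $u=(4D+1)s$ satisfies $c_Du_j\le\gamma_0n_j$. Conjugation preserves each field $k_j$, the genera and the lengths.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Lemma~\ref{lem:parameters} with $\gamma_0=\frac12\min_j\min\{r_j,1-r_j\}$. Let $C_j=C_L(E_j,a_jP_j)$ with $a_j=\lfloor r_jn_j\rfloor+g(X_j)$. Its rate is $r_j+o(1)$. By~\eqref{eq:dual}, both $C_j$ and $C_j^\perp$ are evaluation codes of degree in $[\gamma_0n_j,n_j)$, and both have distance $\Omega(n_j)$. So Theorem~\ref{thm:B} applies to both tuples over $F$.

\emph{Descent to $\F_2$.} Let $F=\F_{2^d}$, and let $\hat C_j$ be the binary expansion of $C_j$ in a basis of $F$. Its dual is the expansion of $C_j^\perp$ in the trace-dual basis, so it suffices to treat one of the two tuples. Above each point of $\Omega$ lies a block of $d^D$ binary cells.

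Extend scalars from $\F_2$ to $F$. The isomorphism $F\otimes_{\F_2}F\cong F^d$ identifies the $F$-span of $\hat C_j$ with the direct sum of the $d$ Galois conjugates of $C_j$. Thus an invertible map acting within blocks identifies the $F$-span of the binary sum code with the direct sum of the sum codes of $d^D$ conjugate tuples. Lemma~\ref{lem:parameters} covers all of them.

Let a binary word $y$ be at distance $w$ from the binary sum code. Each of its $d^D$ components is at distance at most $w$ from its own sum code, so the decoders return sets of size at most $Kw$. Over $F$, the word $y$ is a codeword plus an array supported on the blocks above the union of these sets. This is a linear system with binary coefficients, so it has a binary solution. We obtain a $d^{2D}K$-decoder.

Likewise, let $x$ be a binary codeword, and let $M$ be the closure of the set of blocks that it meets. Each component of $x$ is a sum of coded lines in $M$. So $x$ lies in the $F$-span of the binary coded lines above lines of $M$, and hence in their $\F_2$-span. These lines have total length at most $Dd^DK\wt(x)$, and the decomposition is again found by linear algebra.

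\emph{Equal lengths.} The $n_j$ are powers of two within a factor $\Lambda$ of one another. Replace $\hat C_j$ by the direct sum of $\max_kn_k/n_j$ copies of itself. Duals are direct sums as well, and the new sum code is a direct sum of copies of the old one. Rates and the decoding factor are unchanged, while relative distance and expansion fall by a factor of at most $\Lambda$.
\end{proof}

\section{Quantum product codes}\label{sec:quantum}

Let $C_j^0\subseteq C_j^1$ be codes on $E_j$. Their \emph{subsystem product}~\cite{GG25} is given by
\[
Q_Z=\bigotimes_jC_j^1,\qquad Q_X=\bigotimes_j(C_j^0)^\perp .
\]
Its length is $N=|\Omega|$ and its dimension is $\prod_j\dim(C_j^1/C_j^0)$. The gauge spaces $Q_X^\perp=S(C_1^0,\dots,C_D^0)$ and $Q_Z^\perp$ are spanned by coded lines. To decode errors of one type, one receives $y=c+e$ with $c\in Q_Z+Q_X^\perp$ and must find $c$ modulo $Q_X^\perp$. Errors of the other type give the same problem for the pairs $(C_j^1)^\perp\subseteq(C_j^0)^\perp$.

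\begin{proposition}[Decoding the product]\label{prop:quantum}
Suppose that each tuple $(C_j^1,C_{j+1}^0,\dots,C_D^0)$ is $\rho$-product-expanding and has a $K$-decoder. If $\wt(e)<(\rho/(K+1))^DN$, then $c$ modulo $Q_X^\perp$ can be computed from $y$ in polynomial time.
\end{proposition}

\begin{proof}
We use induction on $D$. For $D=0$ the bound forces $e=0$. In general $c$ belongs to $S'=S(C_1^1,C_2^0,\dots,C_D^0)$. The decoder finds $e'$ with $y-e'\in S'$ and $\wt(e')\le K\wt(e)$. Then $e-e'\in S'$. By expansion, $e-e'=x_1+\dots+x_D$, where $x_j$ is a sum of coded lines in direction $j$, and $x_1$ uses at most $(K+1)\wt(e)/(\rho n_1)$ lines.

Contract $y-e'=c+\sum_jx_j$ in direction $1$ with a vector $a\in(C_1^0)^\perp$. The terms $x_2,\dots,x_D$ contribute a word of $S(C_2^0,\dots,C_D^0)$. The term $x_1$ contributes an error of weight less than $(\rho/(K+1))^{D-1}N/n_1$. By induction we recover the contraction of $c$ modulo $S(C_2^0,\dots,C_D^0)$. As $a$ runs through a basis, this gives the pairing of $c$ with all of $Q_X$.
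\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C}]
Take $D\ge1/\epsilon$, and apply Lemma~\ref{lem:parameters} with $\gamma_0=1/(5r)$. Choose a set $E_j'$ of $\ell_j=\lfloor n_j/(4r)\rfloor$ further rational points on $X_j$, and put
\[
C_j^1=C_L(E_j,\,2\ell_jP_j),\qquad C_j^0=C_L(E_j,\,2\ell_jP_j-E_j').
\]
Since $\ell_j>2g_j-2$, evaluation on $E_j'$ identifies $C_j^1/C_j^0$ with $F^{E_j'}$. The dimension is therefore $\prod_j\ell_j=\Theta(N)$. The gauge generators have weight at most $\max_jn_j=O(N^{1/D})$.

These codes and their duals are evaluation codes with degrees in $[\gamma_0n_j,n_j)$. By Theorem~\ref{thm:B}, Proposition~\ref{prop:quantum} applies to both types of error, and gives the decoder. It also gives linear distance. Indeed, a word $c\in Q_Z+Q_X^\perp$ of weight below the decoding radius can be read as $c+0$ or as $0+c$, so $c\in Q_X^\perp$; the other type is symmetric.

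For the gate, let $\Omega'=\prod_jE_j'$. With the gauge fixed as in~\cite{GG25}, the basis state labelled by $w\in F^{\Omega'}$ is the uniform superposition of the arrays $f|_\Omega$, over all $f\in V(2\ell)$ with $f|_{\Omega'}=w$. Since $2r\ell_j<n_j$, evaluation on $\Omega$ is injective on $V(2r\ell)$. So there are coefficients $b_z\in F$ with
\[
\sum_{z\in\Omega}b_z\,f_1(z)\cdots f_r(z)=\sum_{z\in\Omega'}f_1(z)\cdots f_r(z)\qquad\text{for all }f_1,\dots,f_r\in V(2\ell).
\]
On $r$ code blocks, apply at each $z\in\Omega$ the gate with phase $(-1)^{\operatorname{Tr}(b_zx_1\cdots x_r)}$, where $x_1,\dots,x_r$ are the symbols at $z$. By the identity above, this induces $C^{r-1}Z$ at every logical position.
\end{proof}

\end{document}
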